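\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\cost}{cost}

\title{Decomposing a random graph into prescribed spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S_1,\dots,S_t$ be forests on $n$ vertices with bounded maximum degree and with $m\le\binom n2$ edges in total. Suppose that $t\ge K\log n$, and that a positive proportion of the forests have linearly many leaves and satisfy a divisibility condition on their degrees. We show that w.h.p.\ the random graph with $n$ vertices and $m$ edges can be partitioned into copies of $S_1,\dots,S_t$, with no edge left over. All of the forests may be spanning trees. Neither condition can be omitted, and the bound on $t$ is optimal up to the constant $K$. As an application we solve the packing problem exactly for every bounded degree spanning tree $S$ that meets the two conditions: for all $p\ge K\log n/n$, a graph $G\sim\cG(n,p)$ w.h.p.\ contains $\lfloor e(G)/(n-1)\rfloor$ edge-disjoint copies of $S$. We also obtain decompositions of complete graphs and of random regular graphs.
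\end{abstract}

\section{Introduction}

We work with the two classical models of random graphs on the vertex set $[n]$. In $\cG(n,p)$ every pair is an edge independently with probability $p$, and $\cG(n,m)$ is the uniform distribution on graphs with $m$ edges. A graph $G$ \emph{decomposes} into $S_1,\dots,S_t$ if its edge set can be partitioned into copies of these graphs.

The appearance of a single spanning tree is well understood. Montgomery~\cite{Mon} proved that $\cG(n,p)$ typically contains a given spanning tree of bounded degree once $p\ge K\log n/n$, and Frankston, Kahn, Narayanan and Park~\cite{FKNP} derived this from their general theorem on spread measures. The next step is to ask for many copies. Ferber, Kronenberg, Mousset and Shikhelman~\cite{FKMS} posed this problem for rainbow copies of an arbitrary graph in a randomly edge-colored random graph. Its uncolored form is as follows.

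\begin{question}\label{q}
Let $S$ be a graph on $n$ vertices. What is the largest number of edge-disjoint copies of $S$ in a typical $G\sim\cG(n,p)$?
\end{question}

When $S$ is a Hamilton cycle the answer is $\lfloor\delta(G)/2\rfloor$, by the work of Knox, K\"uhn and Osthus~\cite{KKO}, Krivelevich and Samotij~\cite{KS}, and K\"uhn and Osthus~\cite{KO}. Gao, P\'erez-Gim\'enez and Sato~\cite{GPS} showed that the largest number of edge-disjoint spanning trees, of \emph{unrestricted} shapes, is $\min\{\delta(G),\lfloor e(G)/(n-1)\rfloor\}$. For \emph{prescribed} trees there is an approximate answer. Ferber and Samotij~\cite{FS} packed any $(1-\eps)np/2$ spanning trees of maximum degree at most $(np)^{1/6}/(\log n)^6$ into $\cG(n,p)$, for $p\ge(\log n)^{36}/n$.

Exact packings of prescribed trees have been studied intensively in \emph{dense} graphs, motivated by the conjectures of Ringel and of Gy\'arf\'as and Lehel. Joos, Kim, K\"uhn and Osthus~\cite{JKKO} decomposed dense quasirandom graphs into bounded degree trees. Allen, B\"ottcher, Clemens and Taraz~\cite{ABCT} did so for degenerate graphs with many leaves, and Ringel's conjecture was proved for large $n$ in~\cite{MPS,KSt}. All these results need linearly many of the guest graphs to miss linearly many vertices, and this spare room is used to place the last edges.

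In this paper we prove an exact result that holds from logarithmic average degree up to the complete graph, and in which every guest may be spanning. Let $S$ be a forest on $n$ vertices, possibly with isolated vertices. A degree is \emph{$\alpha$-popular} if at least $\alpha n$ vertices of $S$ have that degree. We call $S$ \emph{$\alpha$-flexible} if the degree $1$ is $\alpha$-popular and
\[
\gcd\{i-1 \mid i\text{ is $\alpha$-popular}\}=1.
\]
For example, $S$ is $\alpha$-flexible if it has $\alpha n$ leaves and either $\alpha n$ vertices of degree two or $\alpha n$ isolated vertices. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\alpha>0$ and $\Delta\ge2$ there is a constant $K$ such that the following holds. Let $S_1,\dots,S_t$ be forests on $n$ vertices with maximum degree at most $\Delta$, and suppose that
\begin{enumerate}[$(i)$]
\item $t\ge K\log n$,
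\item at least $\alpha t$ of the forests are $\alpha$-flexible, and
\item $m:=\sum_a e(S_a)\le\binom n2$.
\end{enumerate}
Then w.h.p.\ a graph $G\sim\cG(n,m)$ decomposes into $S_1,\dots,S_t$.
\end{theorem}

\begin{remark}
For spanning trees, $(i)$ is optimal up to the value of $K$, because $G$ must be connected. Neither half of the definition of flexibility can be omitted. A union of $t$ Hamilton paths has maximum degree at most $2t$, and in an edge-disjoint union of spanning trees with only odd degrees, all degrees have the same parity. A sparse random graph with $t(n-1)$ edges typically has neither property.
\end{remark}

We give three applications, which are proved in Section~\ref{sec:apps}. In each of them $\alpha$ and $\Delta$ are fixed and $K=K(\alpha,\Delta)$ is large. The first answers Question~\ref{q} for flexible forests, and in particular for flexible spanning trees.

\begin{theorem}\label{thm:exact}
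Let $S$ be an $\alpha$-flexible forest on $n$ vertices with maximum degree at most $\Delta$, and let $K\log n/n\le p\le1$. Then w.h.p.\ the largest number of edge-disjoint copies of $S$ in $G\sim\cG(n,p)$ is exactly $\lfloor e(G)/e(S)\rfloor$.
\end{theorem}

Thus, in this range, prescribing a flexible shape for the trees in the theorem of~\cite{GPS} does not cost a single tree. The second application is deterministic. It is not covered by the dense results quoted above, because all the trees are spanning.

\begin{theorem}\label{thm:complete}
Let $n$ be even and sufficiently large. Let $S_1,\dots,S_{n/2}$ be trees on $n$ vertices with maximum degree at most $\Delta$, at least $\alpha n$ of which are $\alpha$-flexible. Then $K_n$ decomposes into $S_1,\dots,S_{n/2}$.
\end{theorem}

\begin{theorem}\label{thm:regular}
Let $K\log n\le d\le n/K$. Let $S_1,\dots,S_t$ be forests on $n$ vertices with maximum degree at most $\Delta$ and $dn/2$ edges in total, at least $\alpha t$ of which are $\alpha$-flexible. Then w.h.p.\ a random $d$-regular graph on $n$ vertices decomposes into $S_1,\dots,S_t$.
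\end{theorem}

Our proof does not handle colors, so it leaves open the rainbow problem of~\cite{FKMS} for these trees. We expect the same exact answer there.

\begin{conjecture}
Let $\eps>0$, let $S$ be an $\alpha$-flexible spanning tree of bounded degree, and let $p=\omega(\log n/n)$. If the edges of $G\sim\cG(n,p)$ are colored at random with $(1+\eps)n$ colors, then w.h.p.\ there are $\lfloor e(G)/(n-1)\rfloor$ edge-disjoint rainbow copies of $S$.
\end{conjecture}

\subsection{Notation and Terminology}

Host graphs have vertex set $[n]$ and are identified with their edge sets. We write $d_G(v)$ for the degree of $v$, $\Delta(G)$ for the maximum degree, and $e_G(X,Y)$ for the number of edges between $X$ and $Y$. For a function $f$ and a set $X$ we put $f(X)=\sum_{x\in X}f(x)$. The set $\Omega_p$ contains each element of $\Omega$ independently with probability $p$. The model $\cG(\mathbf d)$ is the uniform distribution on graphs with degree sequence $\mathbf d=(d_v)_{v\in[n]}$. Logarithms are natural, $n$ is large, and w.h.p.\ means with probability $1-o(1)$, uniformly in the forests.

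A forest with $\alpha n$ leaves and maximum degree at most $\Delta$ has $\alpha n/\Delta$ vertex-disjoint pendant edges. To \emph{trim $S$ by $h$} is to select $h$ of these edges, designate a leaf in each, call the other endpoint its \emph{parent}, and delete the selected edges while keeping all vertices. Suppose that a bijection $\phi\colon V(S)\to[n]$ maps the parents onto $P$ and the designated leaves onto $U$. Then the image of the trimmed forest, together with \emph{any} perfect matching between $P$ and $U$, is a copy of $S$. In this copy $v$ has degree $d_S(\phi^{-1}(v))$.

\section{Tools and auxiliary results}

Besides standard tools, we need three things: a graph that absorbs arbitrary leftover edges, a way to find many random forests inside $\cG(n,p)$, and a way to control their degrees exactly.

\subsection{Probabilistic tools}

The following two inequalities can be found in~\cite[Chapter 2]{JLR}.

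\begin{lemma}[Chernoff]
Let $Z$ be hypergeometric, or a sum of independent $\{0,1\}$-variables, with mean $\mu$. Then $\Pr[|Z-\mu|\ge x]\le2e^{-x^2/(2\mu+x)}$ for every $x>0$.
\end{lemma}

\begin{lemma}[Azuma]
Let $Z_1,\dots,Z_t\in[0,b]$ be revealed one at a time, and let $\mu_i$ be the expectation of $Z_i$ given the past. Then $\Pr[|\sum_i(Z_i-\mu_i)|\ge x]\le2e^{-x^2/(2tb^2)}$ for every $x>0$.
\end{lemma}

\subsection{Factors in bipartite graphs}

We use three classical consequences of the integrality of flows (see~\cite{Sch}).

\begin{lemma}\label{lem:flows}
\begin{enumerate}[$(i)$]
\item (K\"onig) A $\mu$-regular bipartite graph decomposes into $\mu$ perfect matchings.
\item (Ore) Let $R$ be a bipartite graph with parts $P,U$, and let $f\colon P\cup U\to\mathbb Z_{\ge0}$ satisfy $f(P)=f(U)$. If $e_R(X,Y)\ge f(X)+f(Y)-f(U)$ for all $X\subseteq P$ and $Y\subseteq U$, then $R$ has a subgraph with degrees $f$.
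\item If a real matrix has integer row and column sums, then its entries can be rounded up or down without changing these sums.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:factor}
For every $\xi>0$ there are $\delta,K>0$ such that the following holds. Let $P,U\subseteq[n]$ be disjoint sets of size at least $\xi n$. Let $R$ contain each pair between them independently with probability at least $r/n$, where $r\ge K\log n$. Then with probability at least $1-n^{-2}$, for every graph $B$ with $\Delta(B)\le\delta r$, every $0<b\le\delta r$, and every integer-valued $f\colon P\cup U\to[b/4,b]$ with $f(P)=f(U)$, the graph $R\setminus B$ has a subgraph with degrees $f$.
\end{lemma}

\begin{proof}
We may assume that all the probabilities equal $r/n$. Put $\mu=\xi/100$ and $\delta=\mu/4$. By Chernoff's inequality and the union bound, with the required probability all degrees in $R$ are at least $\xi r/2$, and all sets $X,Y$ on opposite sides satisfy
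\begin{enumerate}[(a)]
\item $e_R(X,Y)\le\xi r|X|/4$ if $|X|\le\mu n$ and $|Y|\le4|X|$, and
\item $e_R(X,Y)\ge\mu r|X|/2$ if $|X|,|Y|\ge\mu n$.
\end{enumerate}
Indeed, for (a) there are at most $2n^{5|X|}$ choices with a given $|X|$, each failing with probability $e^{-\Omega(r|X|)}$. For (b) there are at most $4^n$ choices, each failing with probability $e^{-\Omega(rn)}$.

We check Ore's condition. By symmetry assume $|X|\le|Y|$. The quantity $f(X)+f(Y)-f(U)$ is at most $b|X|$, and we may assume that it is positive. Then $f(U\setminus Y)<f(X)$, so $|U\setminus Y|\le4|X|$. If $|X|\le\mu n$, the minimum degree and (a) give $e_R(X,Y)\ge\xi r|X|/4$. Otherwise (b) applies. In both cases $e_{R\setminus B}(X,Y)\ge(\mu/2-\delta)r|X|\ge b|X|$.
\end{proof}

\subsection{An absorbing graph}

A \emph{frame} consists of two disjoint sets $P,U\subseteq[n]$ of equal size and a positive integer $\mu$, its \emph{multiplicity}. To \emph{fill} it is to give it a $\mu$-regular bipartite graph between $P$ and $U$. The next lemma provides frames that can use up any graph with the right degrees, as long as it contains a certain random graph $R$. The proof moves the uncovered edges into increasingly structured positions, in the spirit of iterative absorption (see~\cite{KKO,JKKO}). Leaves were used to finish a decomposition in~\cite{ABCT}, with guests that are far from spanning. Here the set $U$ that the leaves must cover is fixed in advance.

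\begin{lemma}\label{lem:absorb}
For every $\xi\in(0,1/20)$ there are $C_0,K$ such that the following holds for every integer $D$ with $K\log n\le D\le n/K$. Let $z=\lfloor\xi n\rfloor$. There are a list of frames, with $|P|\in\{4z,5z\}$ and total multiplicity at most $C_0D$, and a function $\rho\colon\binom{[n]}2\to[0,C_0D/n]$, with the following properties. Let $\sigma(v)$ be the total multiplicity of the frames that contain $v$.
\begin{enumerate}[$(i)$]
\item $\sum_u\rho(uv)=\sigma(v)-D$ for every $v$.
\item Let $R$ contain each pair $e$ independently with probability $\rho(e)$. Then w.h.p.\ every graph $H\supseteq R$ with degree sequence $\sigma$ can be partitioned so as to fill all the frames.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix disjoint sets $W_1,W_2$ of size $2z$, $X,Y$ of size $3z$, and $A$ of size $4z$. Let $W=W_1\cup W_2$. Partition $[n]\setminus(A\cup W)$ into $k\le1/\xi$ sets $O_1,\dots,O_k$ of size at most $2z$, and choose $A_i\subseteq A$ of size $4z-|O_i|$. Call a pair \emph{good} if it has exactly one endpoint in $W$, or if it joins $X$ to $Y$. Choose integers $c_1,c_2,c_3,c_4$ in this order, each large in terms of $\xi$ and the previous ones.

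\medskip\noindent\textbf{The frames.}
There are $c_1D$ frames of type 1, each of multiplicity $100$. Such a frame is built from six disjoint sets. The sets $Q_2,Q_5$ have size $2z$ and partition $W$. The sets $Q_3\subseteq X$ and $Q_4\subseteq Y$ have size $2z$. The sets $Q_1,Q_6$ have size $z$. We put
\[
P=Q_1\cup Q_3\cup Q_5,\qquad U=Q_2\cup Q_4\cup Q_6.
\]
All pairs between $Q_i$ and $Q_{i+1}$ are good. If the six sets are chosen uniformly at random, then any given pair of vertices joins $P$ to $U$ with probability bounded below in terms of $\xi$. By Chernoff's inequality we can therefore fix these frames so that every pair joins $P$ to $U$ in at least $5D$ of them. The remaining frames $(P,U,\mu)$ are
\begin{align*}
\text{type 2:}&\quad(X\cup W_1,\ Y\cup W_2,\ c_2D),\\
\text{type 3:}&\quad(O_i\cup A_i,\ W,\ c_3D)\quad\text{for }i\in[k],\\
\text{type 4:}&\quad(A,\ W,\ c_4D).
\end{align*}
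Note that $\sigma$ is constant on $W$.

\medskip\noindent\textbf{The probabilities.}
Let $\rho$ equal $x$ on the pairs between $X$ and $Y$, equal $y_v$ on the pairs between $v\notin W$ and $W$, and vanish elsewhere, where
\begin{align*}
18z^2x&=\sum_{v\notin W}(\sigma(v)-D)-\sum_{v\in W}(\sigma(v)-D)=(2c_2+200c_1)Dz-D(n-8z),\\
4zy_v&=\sigma(v)-D-3zx\cdot\mathbf 1[v\in X\cup Y].
\end{align*}
The second equation gives $(i)$ outside $W$. The first then gives the sum of the equations in $(i)$ over $W$, and these equations are all identical. By the choice of the constants,
\[
0.3c_2D\le3zx\le0.4c_2D,\qquad nx\ge c_2D,\qquad ny_v\ge c_3D\ \ (v\notin W),\qquad ny_v\ge c_4D\ \ (v\in A).
\]

W.h.p.\ the degree in $R$ of every vertex, and its degree into each of the sets $X,Y,O_i$, is within $D$ of its mean. Also, w.h.p.\ the conclusion of Lemma~\ref{lem:factor} holds for each of the $O(D)$ pairs of sets used below. Fix such an $R$, and let $H\supseteq R$ have degree sequence $\sigma$. Then $\Delta(H\setminus R)\le2D$. We fill the frames in order, deleting edges from $H$ as we use them.

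\medskip\noindent\textbf{Type 1.}
The edges of $H$ that are not good lie in $H\setminus R$, so each meets fewer than $4D$ others. Greedily assign each of them to a frame of type 1 in which it joins $P$ to $U$, so that every frame receives a matching.

In such a frame each vertex $v$ needs $f(v)\in\{99,100\}$ further edges, and $f(P)=f(U)$. Define $m_1=f(Q_1)$ and $m_i=f(Q_i)-m_{i-1}$ for $2\le i\le5$. Then $m_5=f(Q_6)$, and every $m_i$ lies in $[97z,102z]$. For $2\le i\le5$, split the demand of each $v\in Q_i$ into a demand towards $Q_{i-1}$ and a demand towards $Q_{i+1}$. Choose the former as equal as possible with sum $m_{i-1}$, so that the latter have sum $m_i$. All demands lie in $[25,100]$, and the edges used by frames of type 1 have maximum degree at most $100c_1D$. So Lemma~\ref{lem:factor}, applied to each $(Q_i,Q_{i+1})$ with $r=c_2D$, fills the frame. After this is done for all frames of type 1, only good edges remain.

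\medskip\noindent\textbf{Type 2.}
Twice the number of remaining edges between $X$ and $Y$ equals the remaining degree sum outside $W$ minus that inside $W$. Frames of types 3 and 4 contribute equally to both sums, so the difference is $c_2D(6z-4z)$. Hence exactly $c_2Dz$ such edges remain, and their maximum degree is at most $3zx+3D\le c_2D/2$. Give all of them to the frame of type 2.

The residual demands on $X$ lie in $[c_2D/2,c_2D]$. Their sum is $2c_2Dz$, which is also the total demand on $W_2$. The same holds for $Y$ and $W_1$. Lemma~\ref{lem:factor}, applied to $(X,W_2)$ and $(Y,W_1)$ with $r=c_3D$, fills the frame. Now every remaining edge has exactly one endpoint in $W$.

\medskip\noindent\textbf{Type 3.}
Each $v\in O_i$ has exactly $c_3D$ remaining edges. Give them to the $i$th frame of type 3. A vertex of $W$ lies in at most
\[
\sum_{v\in O_i}y_v+3D\le\tfrac12(c_3+c_2+100c_1)D+3D\le\tfrac34c_3D
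\]
of these edges. So the residual demands on $W$ lie in $[c_3D/4,c_3D]$, and their sum is $c_3D|A_i|$. The edges used so far have maximum degree at most $(100c_1+c_2+kc_3)D$. Lemma~\ref{lem:factor}, applied to $(A_i,W)$ with $r=c_4D$, fills the frame.

\medskip\noindent\textbf{Type 4.}
All remaining edges join $A$ to $W$, and every vertex of $A\cup W$ has remaining degree $c_4D$. These edges fill the last frame.
\end{proof}

\subsection{Many spread sets in one random set}

Let $\Omega$ be a finite set and let $q\colon\Omega\to[0,\infty)$. A random set $F\subseteq\Omega$ is \emph{$q$-spread} if $\Pr[T\subseteq F]\le\prod_{x\in T}q(x)$ for all $T\subseteq\Omega$. The theorem of~\cite{FKNP} replaces one spread set by a binomial random set, at the cost of a logarithmic factor. We have to replace many spread sets, and can afford the logarithm only once.

An \emph{exposure} is a sequence of random sets $F_1,\dots,F_N\subseteq\Omega$ with weight functions $q_1,\dots,q_N$. The sets are revealed one at a time, possibly along with other information. The function $q_i$ is determined by the first $i-1$ steps, and conditioned on these steps $F_i$ is $q_i$-spread. Each step also has a fixed bound $\ell_i\ge1$ on $|F_i|$. Given $\eps\in(0,1/10]$, put $\beta_i=1+\eps$ if $\ell_i=1$, and $\beta_i=5$ otherwise. The \emph{load} of the exposure is the random function $\Lambda=\sum_i\beta_iq_i$.

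\begin{lemma}\label{lem:dom}
Consider an exposure with $q_i\le\kappa$ for all $i$ and $\sum_i\ell_i\le n^3$. Let $\cA\subseteq2^\Omega$ be increasing, let $\lambda\ge0$, and suppose that $\lambda+5\eps^{-2}\kappa\log n\le p\le1$. Then
\[
\Pr[\Omega_p\notin\cA]\le\Pr\Big[\bigcup_iF_i\notin\cA\ \text{ or }\ \max_x\Lambda(x)>\lambda\Big]+\frac1n.
\]
\end{lemma}

We put random prices on the elements, make each $F_i$ gradually too expensive to use, and compensate by small discounts. Inequality~\eqref{eq:exchange} below is a variant of the counting step of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ}, as refined in~\cite{FKNP,PP}. The steps with $\ell_i=1$ play the role of the edge-by-edge sprinkling in~\cite{FS}.

\begin{proof}
Put $w=\kappa/\eps$ and $L=\lfloor5\eps^{-1}\log n\rfloor$. Let $\pi_0=0$ and $\pi_j=(1+\eps)^{j-1}$ for $1\le j\le L+1$, and write $\Gamma=\pi_{L+1}\ge n^4$. For a family $\cS\subseteq2^\Omega$ and prices $\omega\colon\Omega\to\{\pi_0,\dots,\pi_{L+1}\}$, define
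\[
\cost(\cS,\omega)=\min\big\{\Gamma,\ \min_{S\in\cS}\omega(S)\big\}.
\]
Let $\Phi(\cS,\nu)$ be the expected cost when the prices are independent, and $\omega(x)$ equals $0$ with probability $\nu(x)$, equals each of $\pi_1,\dots,\pi_L$ with probability $w$, and equals $\Gamma$ otherwise. Write $\cS/F=\{S\setminus F\mid S\in\cS\}$.

Suppose that $F$ is $q$-spread with $q\le\kappa$ and $|F|\le\ell$. Let $\beta$ be the corresponding factor, and assume $\nu+\beta q+Lw\le1$. We claim that
\begin{equation}\label{eq:step}
\Phi(\cS,\nu+\beta q)\le\E\,\Phi(\cS/F,\nu)+\ell.
\end{equation}

The lemma follows from~\eqref{eq:step}. Stop the exposure just before the load would exceed $\lambda$ somewhere, making all later sets empty and all later weights zero. Let $\Lambda_i$ be the load of the first $i$ steps, and let $V_i=\Phi(\cA/(F_1\cup\dots\cup F_i),\lambda-\Lambda_i)$. By~\eqref{eq:step}, applied conditionally on the past, $\E V_{i-1}\le\E V_i+\ell_i$. The elements of price less than $\Gamma$ in the definition of $V_0$ form a copy of $\Omega_{\lambda+Lw}$, so $V_0\ge\Gamma\Pr[\Omega_p\notin\cA]$. On the other hand $V_N\le\Gamma$, and $V_N=0$ if $\bigcup_iF_i\in\cA$. It remains to divide by $\Gamma$.

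\medskip\noindent\textbf{An exchange inequality.}
Put $a=q/w\le\eps$ and fix an ordering of $\cS$. Let $S(\omega)$ be the first member of minimum price if the cost is less than $\Gamma$, and let $S(\omega)=\emptyset$ otherwise. Let $A_j(\omega)=\{x\in S(\omega)\mid\omega(x)=\pi_j\}$. Obtain $\omega^j$ from $\omega$ by replacing $\omega(x)$ with $\min\{\omega(x),\pi_j\}$ for $x\in F$.

Fix $j\in[L]$. Suppose that the prices $\omega(x)$ are independent of each other and of $F$, and that each equals $\pi_j$ with probability $w$. Define
\[
T=\{x\in S(\omega^j)\cap F\mid\omega(x)>\pi_j\},\qquad M=\{x\in S(\omega^j)\mid\omega(x)=\pi_j\},
\]
and obtain $\omega'$ from $\omega$ by lowering the prices on $T$ to $\pi_j$. Then $\omega'\ge\omega^j$, with equality on $S(\omega^j)$. Hence $S(\omega')=S(\omega^j)$ and $A_j(\omega')=M\cup T$. The event $\{\omega'=\zeta,\ T=T_0\}$ requires that $T_0\subseteq F$ and that $\omega=\zeta$ outside $T_0$. Therefore
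\begin{equation}\label{eq:exchange}
\Pr[\omega'=\zeta,\ T=T_0]\le\Pr[\omega=\zeta]\cdot\mathbf 1[T_0\subseteq A_j(\zeta)]\prod_{x\in T_0}a(x).
\end{equation}
We will also use that $\pi_{j+1}-\pi_j=\eps\pi_j$ and $\pi_j-\pi_{j-1}\ge\eps\pi_j/(1+\eps)$.

\medskip\noindent\textbf{Case I: $\ell>1$.}
Summing~\eqref{eq:exchange} first over $T_0$ and then over $\zeta$ gives
\[
\E\Big[e^{|T|}\prod_{x\in M\cup T}(1+ea(x))^{-1}\Big]\le1.
\]
By Jensen's inequality, $\E|T|\le e\,\E a(M)+e\eps\,\E|T|$, and so $\E|T|\le4\,\E a(M)$.

Obtain $\tilde\omega$ from $\omega$ by lowering each price $\omega(x)=\pi_j$ to $\pi_{j-1}$, independently with probability $5a(x)\le1/2$. Evaluating the new prices on $S(\omega^j)$, we get
\[
\E\cost(\cS,\tilde\omega^{j+1})-\E\cost(\cS,\omega^j)\le\eps\pi_j\Big(\E|T|-\frac5{1+\eps}\,\E a(M)\Big)\le0.
\]
The prices $\tilde\omega(x)$ are again independent of each other and of $F$, and the probability of $\pi_{j+1}$ has not changed. So we may start with the prices defining $\Phi(\cdot,\nu)$ and repeat this for $j=1,\dots,L$. At the start, $\cost(\cS,\omega^1)\le\cost(\cS/F,\omega)+\ell$. At the end the prices on $F$ are capped at $\Gamma$, which has no effect. The final price of $x$ is $0$ with probability $\nu(x)+5q(x)$, is each of $\pi_1,\dots,\pi_{L-1}$ with probability $w$, and is $\pi_L$ with probability at most $w$. The final expected cost is thus at least $\Phi(\cS,\nu+5q)$, which proves~\eqref{eq:step}.

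\medskip\noindent\textbf{Case II: $\ell=1$.}
Let $\omega$ be the prices defining $\Phi(\cdot,\nu)$, and let $g=\cost(\cS,\omega)-\cost(\cS/F,\omega)\le\Gamma$. If $g>\pi_j$, then $\cost(\cS,\omega^j)<\cost(\cS,\omega)$, so $T\ne\emptyset$. By~\eqref{eq:exchange} this has probability at most $\E a(A_j(\omega))$. Hence
\[
\E g\le1+\sum_{j=1}^L\eps\pi_j\,\E a(A_j(\omega)).
\]
Now lower each price $\omega(x)=\pi_j$ with $j\in[L]$ to $\pi_{j-1}$, independently with probability $(1+\eps)a(x)$. Evaluating on $S(\omega)$ shows that the expected cost drops by at least the displayed sum. As in Case I, the resulting expected cost is at least $\Phi(\cS,\nu+(1+\eps)q)$. This proves~\eqref{eq:step}.
\end{proof}

\subsection{Random embeddings of forests}

All forests in this subsection have at most $n$ vertices and maximum degree at most $\Delta$. Let $S$ be such a forest, and let $B$ be a graph of forbidden pairs with $\Delta(B)\le b$, where $b\ge2$. Some vertices of $S$ may be \emph{pinned} to distinct images in $[n]$. The other $N$ vertices are divided into \emph{classes}, and each class has a target set of the same size. The targets are disjoint from each other and from the pinned images. An embedding is \emph{admissible} if it respects the pins, maps each class onto its target, and maps no edge with an unpinned endpoint into $B$.

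The next two lemmas use the switching of Sauer and Spencer~\cite{SS} and the notion of vertex spread from~\cite{PSSS}.

\begin{lemma}\label{lem:switch}
Suppose that every class has size at least $s\ge20\Delta b$. Then admissible embeddings exist, and a uniformly random one, $\phi$, has the following properties.
\begin{enumerate}[$(i)$]
\item Condition on the images of some vertices. If $x$ is not among them, and its class has $c>3\Delta b$ unexposed vertices, then $\phi(x)$ takes each value with probability at most $1/(c-3\Delta b)$.
\item Any $k$ unpinned vertices have prescribed images with probability at most $(e4^{\Delta N/s}/s)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi$ be admissible with $\phi(x)=u$, and let $x'$ be another unexposed vertex of the same class. Exchanging the images of $x$ and $x'$ preserves admissibility unless $x'$ is adjacent to $x$, or $\phi(x')$ is $B$-adjacent to the image of a neighbor of $x$, or $u$ is $B$-adjacent to the image of a neighbor of $x'$. This leaves at least $c-1-\Delta-2\Delta b\ge c-3\Delta b$ choices. The new embedding determines $x'$ and $\phi$, so $(i)$ holds whenever admissible embeddings exist.

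Now start with all embeddings that respect the pins and classes, and impose the conditions on the at most $\Delta N$ relevant edges one at a time. Apply $(i)$ to the forest of edges already treated, conditioning on one endpoint of the next edge. That edge lands in $B$ with probability at most $b/(s-1-3\Delta b)\le1/2$. So at least a $2^{-\Delta N}$ fraction of the embeddings is admissible.

For $k\le s/2$, part $(i)$ bounds the probability in $(ii)$ by $(3/s)^k$. For $k>s/2$, the inequality $c(c-1)\cdots(c-r+1)\ge(c/e)^r$ bounds it by $2^{\Delta N}(e/s)^k$. Both bounds imply $(ii)$.
\end{proof}

\begin{lemma}\label{lem:edge}
Consider random embeddings of $r$ forests, each with at most $N$ unpinned vertices and at most one pinned vertex in every component. Suppose that, for every $k$, any $k$ unpinned vertices of these forests have prescribed images with probability at most $(C/N)^k$, where $C\ge1$. Then the union of the images is $(r\Delta C^2/N)$-spread.
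\end{lemma}

\begin{proof}
Let $T$ be a set of pairs. There are $r^{|T|}$ ways to distribute its elements among the forests. Consider a component, with $k\ge1$ edges, of the part given to one forest. If it contains a pinned image, then it has at most $\Delta^k$ possible preimages, each prescribing the images of $k$ unpinned vertices. Otherwise it has at most $N\Delta^k$, each prescribing $k+1$. In either case it contributes a factor of at most $(\Delta C^2/N)^k$ to the union bound.
\end{proof}

In two situations the factor $5$ in the load can be confined to a small part of the forest.

\begin{lemma}\label{lem:sharp}
Let $0<\eps\le\xi/10\le1/10$ and $b\le\eps n/(20\Delta)$. Suppose that there are no pins, and that either $S$ has a single class of size $n$, or $S$ is a perfect matching between two classes of size $h\ge\xi n$. Then the image of a uniformly random admissible embedding has an exposure with $\sum_i\ell_i\le n$ whose load satisfies, for every pair $e$,
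\[
\Lambda(e)\le\frac C{\eps n}\qquad\text{and}\qquad\E\Lambda(e)\le\mu(e)+\frac{C\eps}n.
\]
Here $C=C(\Delta,\xi)$. In the first case $\mu(e)=2e(S)/n^2$. In the second case $\mu(e)=1/h$ if $e$ joins the two targets, and $\mu(e)=0$ otherwise.
\end{lemma}

\begin{proof}
Order the vertices so that each has at most one earlier neighbor. For the matching, list the edges one after another. Let $s=\lceil\eps n\rceil$. Every class has at least $s$ of the last $2s$ vertices.

Reveal the images of the other vertices one at a time. Each step reveals at most one edge, and we let $q_i(e)$ be the conditional probability that this edge is $e$. By Lemma~\ref{lem:switch}$(i)$ we have $q_i\le2/s$, and at most $2\Delta$ steps give positive weight to $e$. The expected total weight of $e$ in these steps is at most $\Pr[e\in\phi(S)]$, which is at most $\mu(e)+O(\eps/n)$ by the same lemma.

Reveal the remaining edges in one step. Every component of the forest that they form contains at most one vertex revealed earlier. So their image is conditionally $O(1/s)$-spread, by Lemmas~\ref{lem:switch}$(ii)$ and~\ref{lem:edge}. Let $Z$ consist of the last $2s$ vertices and their earlier neighbors. The set $\phi(Z)$ is known before this step, so we may put weight $O(1/s)$ on the pairs inside it and weight zero elsewhere. Since $|Z|\le4s$, we have $\Pr[e\subseteq\phi(Z)]=O(\eps^2)$. The expected weight of $e$ in this step is therefore $O(\eps/n)$.
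\end{proof}

The next lemma is where the divisibility condition is used. A bounded number of flexible forests can realize a given degree sequence exactly while remaining spread.

\begin{lemma}\label{lem:degrees}
For all $\alpha,\Delta$ there are $k_0,C,\delta>0$ such that the following holds. Let $S_1,\dots,S_{k_0}$ be $\alpha$-flexible forests on $n$ vertices with the same $\alpha$-popular degrees, and let $\Delta(B)\le\delta n$. Let $\tau\colon[n]\to\mathbb Z$ have sum $2\sum_ae(S_a)$ and differ from its average $\bar\tau$ by at most $2$. Then there are random edge-disjoint copies of the forests in $K_n\setminus B$ whose union has degree sequence $\tau$ and is $(C/n)$-spread.
\end{lemma}

\begin{proof}
Let $I$ be the set of popular degrees other than $1$, and fix integers $b_i$ with $\sum_{i\in I}b_i(i-1)=1$. Choose $k$ large, and then $k_0$ much larger. Until the last paragraph of the proof, implicit constants depend only on $\alpha$ and $\Delta$.

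Give the forests types $i(a)\in I$, as evenly as possible, and let $h=\lfloor\alpha n/2\rfloor$. List the vertices of $S_a$ as follows. First come $h$ leaves and $h$ vertices of degree $i(a)$, which we call \emph{free}. The other vertices follow in order of degree, and we cut them into $k$ consecutive blocks of nearly equal size. Let $\psi_a(y)=(1+i(a))/2$ for $y\le2h$, and let $\psi_a(y)$ be the degree of the $y$th vertex for $y>2h$. Then $\psi_a$ has sum $2e(S_a)$ and total variation at most $2\Delta$.

Split $[n]$ into $k$ nearly equal cells. For each $a$ we choose an ordering of the cells and list $[n]$ cell by cell. The first $2h$ vertices of this list form the \emph{zone} $Z_a$. The target of a block is the set of vertices in the same positions. Suppose that the blocks are mapped onto their targets in any way. The \emph{value} of $v$ in $S_a$ is $(1+i(a))/2$ if $v\in Z_a$, and the degree of its preimage otherwise. We claim that the orderings can be chosen so that
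\begin{enumerate}[(a)]
\item for all $u,v\in[n]$ and $i\in I$, the number $N_i(u,v)$ of zones of type $i$ that contain $u$ and $v$ is $\Omega(k_0)$, and
\item however the blocks are mapped onto their targets, the sum of the values of each vertex is $\bar\tau+O(k_0/k)$.
\end{enumerate}
Choose them independently at random. Two given cells both lie in $Z_a$ with probability at least $\alpha^2/2$. The value of a vertex in the $j$th cell lies between the minimum and the maximum of $\psi_a$ on $\{y\mid|y-jn/k|\le3n/k\}$. Both bounds have average $2e(S_a)/n+O(1/k)$ over $j\in[k]$. There are only $O(k^2)$ conditions, so Azuma's inequality proves the claim for large $k_0$. Fix such orderings.

We embed in two rounds. Each embedding is uniformly random among the admissible ones, with $B$ and all previously embedded edges forbidden. In the first round we embed the subforests induced by the non-free vertices, using the blocks as classes. Let $y(v)$ be the sum of the degrees, in the full forests, of the vertices mapped to $v$. Put $n_i(v)=N_i(v,v)$. If $v$ receives a vertex of degree $i$ in $c_i(v)$ zones of type $i$, and a leaf in the other zones, then its final degree will be
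\begin{equation}\label{eq:final}
y(v)+\sum_{i\in I}\big(n_i(v)+(i-1)c_i(v)\big).
\end{equation}
Round the numbers $n_i(v)/2$ to integers $\hat c_i(v)$, preserving their sum over $v$. Let $f(v)$ be $\tau(v)$ minus the value of~\eqref{eq:final} at $\hat c$. Then $\sum_vf(v)=0$, and $|f|=O(k_0/k)$ by (b). With $c_i=\hat c_i+b_if$, the expression~\eqref{eq:final} equals $\tau(v)$.

To realize these numbers, put $g_i=c_i-n_i/2$, which has sum zero. For $a$ of type $i$ and $u\in Z_a$, set
\[
x_{a,u}=\frac12+\sum_{v\in Z_a}\frac{g_i(u)-g_i(v)}{n\,N_i(u,v)},
\]
and set $x_{a,u}=0$ for $u\notin Z_a$. By (a) the sum is $O(1/k)$, so $x_{a,u}\in[0,1]$. By antisymmetry $\sum_ux_{a,u}=h$. Summing over the forests of type $i$ gives $\sum_ax_{a,u}=n_i(u)/2+g_i(u)=c_i(u)$. Round this matrix by Lemma~\ref{lem:flows}$(iii)$, separately for each type. In the second round we extend each embedding by mapping the free vertices of degree $i(a)$ onto $\{u\mid x_{a,u}=1\}$ and the free leaves onto the rest of $Z_a$. The union has degree sequence $\tau$.

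In each of the $2k_0$ embedding steps all classes have linear size. So Lemma~\ref{lem:switch}$(ii)$ applies conditionally on the earlier steps, provided that $\delta$ is small. Multiplying these bounds gives the hypothesis of Lemma~\ref{lem:edge} with $N=n$ and no pins. Hence the union is $(C/n)$-spread.
\end{proof}

\subsection{The model $\cG(\mathbf d)$}

We must know the degrees of the host graph before we embed the forests. The following coupling allows this at the cost of a small fraction of the edges. It is a version of the lower half of the Kim--Vu sandwich~\cite{KV,DFRS,GIM}, and we include a short proof along the lines of~\cite{DFRS}.

\begin{lemma}\label{lem:couple}
For every $\eps\in(0,1)$ there are $\delta,K>0$ such that the following holds. Let $\mathbf d$ be a graphical sequence with average $d$, where $K\log n\le d\le n/K$ and $|d_v-d|\le\delta d$ for all $v$. Then $G\sim\cG(\mathbf d)$ and $G'\sim\cG(n,(1-\eps)d/n)$ can be coupled so that w.h.p.\ $G'\subseteq G$.
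\end{lemma}

\begin{proof}
Let $\delta=\eps/100$ and $m=dn/2$. Reveal the edges of $G$ in a random order $e_1,\dots,e_m$, and put $H_i=\{e_1,\dots,e_i\}$. By Chernoff's inequality, w.h.p.\ for every $i\le(1-\eps/4)m$ all degrees in $G\setminus H_i$ are $(1\pm2\delta)r$, where $r=2(m-i)/n$. Condition on an $H_i$ with this property. Then $G\setminus H_i$ is uniform among the graphs that have the residual degrees and avoid $H_i$.

Fix $uv\notin H_i$. Let $\mathcal C_1$ and $\mathcal C_0$ be the sets of those graphs that do and do not contain $uv$. In a graph of $\mathcal C_0$, choose edges $ux,vy$ and an ordered edge $ab$. Require that $a,b\notin\{u,v,x,y\}$ and that $xa,yb$ belong neither to the graph nor to $H_i$. There are at least $(1-2\delta)^2r^2(n-8d)r$ choices. Replacing $ux,vy,ab$ by $uv,xa,yb$ gives a graph of $\mathcal C_1$, and each such graph arises at most $(nr)^2$ times. Hence $|\mathcal C_1|/|\mathcal C_0|\ge(1-5\delta)r/n$. It follows that
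\[
\Pr[e_{i+1}=uv\mid H_i]\ge\frac{(1-6\delta)r/n}{nr/2}\ge\frac{1-7\delta}{\binom n2}.
\]

Let $f_1,f_2,\dots$ be independent, each equal to any given pair with probability $(1-7\delta)/\binom n2$ and void otherwise. As long as the degree condition holds, we can couple so that $e_{i+1}=f_{i+1}$ whenever $f_{i+1}$ is a pair outside $H_i$. Let $M$ be an independent Poisson variable with mean $(1-\eps/2)m$. Then w.h.p.\ $G$ contains all pairs among $f_1,\dots,f_M$. These pairs form a binomial random graph with edge probability at least $(1-\eps)d/n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first prove a statement about sparse graphs with a fixed degree sequence. Theorem~\ref{thm:main} will follow from it and Lemma~\ref{lem:couple}.

\begin{theorem}\label{thm:fixed}
For all $\alpha>0$ and $\Delta\ge2$ there are $\eta,K>0$ such that the following holds. Let $S_1,\dots,S_t$ and $m$ be as in Theorem~\ref{thm:main}, with $K\log n\le t\le n/K$, and put $d=2m/n$. Let $\mathbf d$ be a sequence of integers with sum $2m$ and $|d_v-d|\le\eta d$ for all $v$. Then w.h.p.\ $G'\sim\cG(n,(1-\eta)d/n)$ is such that every graph $G\supseteq G'$ with degree sequence $\mathbf d$ decomposes into $S_1,\dots,S_t$.
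\end{theorem}

The absorbing graph will take care of a leftover of degree about $\gamma d$, for a small constant $\gamma$. The forests that it needs are embedded wastefully, and the waste is larger than this leftover. We therefore cover most of the waste with pendant edges of the other forests. All remaining losses are of order $\gamma^2d$.

\begin{proof}
Choose $\gamma>0$ small in terms of $\alpha$ and $\Delta$, put $\eta=\gamma^2$, and then choose $K$ large. Implicit constants depend only on $\alpha$ and $\Delta$. A flexible forest has at least $\alpha n/2$ edges, so $\alpha^2t\le d\le2t$. Put
\[
p=d/n,\qquad\xi=\alpha/(20\Delta),\qquad z=\lfloor\xi n\rfloor,\qquad\theta=z/n,\qquad D=\lfloor\gamma d\rfloor.
\]
Take the frames and the functions $\sigma,\rho$ from Lemma~\ref{lem:absorb}. Let $t_0=O(\gamma d)$ be the total multiplicity of the frames.

At least $\alpha2^{-\Delta}t$ flexible forests have the same popular degrees. Among them choose $t_0$ \emph{absorbers}, and also $M=\lceil\Delta t_0+\gamma d\rceil$ groups of $k_0$ \emph{correctors} each, with $k_0$ from Lemma~\ref{lem:degrees}. These $O(\gamma d)$ forests are \emph{special}, and the others are \emph{ordinary}. To each frame $(P,U,\mu)$ assign $\mu$ absorbers, and trim them by $|P|$. Let $\cL$ index the flexible ordinary forests, and trim these by $z$. Write
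\[
t_1=|\cL|\ge\alpha t/2,\qquad\bar d=\frac2n\sum_{a\text{ special}}e(S_a)=O(\gamma d).
\]
For a sufficiently large $C=C(\alpha,\Delta)$, define
\[
p_1=\frac{d-\bar d-2\theta t_1}n+C\gamma^2p,\qquad p_2=C\gamma p,\qquad p_3=(1-\eta)p-p_1-p_2.
\]
We have $\rho\le p_2/2$. With $j=p_2n+D-\bar d=O(\gamma d)$, we also have
\begin{equation}\label{eq:p3}
p_3n=2\theta t_1-j+D-O(\gamma^2d).
\end{equation}

Generate $G'$ as a disjoint union $G_1\cup G_2\cup G_3$, placing each pair independently in $G_i$ with probability $p_i$. Let $R\subseteq G_2$ retain each edge $e$ with probability $\rho(e)/p_2$. W.h.p.\ $R$ satisfies Lemma~\ref{lem:absorb}$(ii)$, $\Delta(G')\le2d$, and for all $v$,
\begin{equation}\label{eq:deg}
d_R(v)=\sigma(v)-D\pm\gamma^2d,\qquad d_{G_2}(v)=p_2n\pm\gamma^2d.
\end{equation}

We reveal $R$, $G_1$, $G_2\setminus R$ and $G_3$ in this order. Given the earlier graphs, each remaining pair lies in the next one independently, with probability at least $p_1$, $p_2/2$ and $p_3$ respectively. In steps (I), (II) and (IV) we describe an auxiliary random process that ignores the next graph. We then apply Lemma~\ref{lem:dom}, with $\Omega$ the set of remaining pairs, to find one of its successful outcomes inside that graph. In each process we forbid the graphs already revealed and all edges embedded so far. The forbidden graph thus has maximum degree at most $2d+\Delta t=O(n/K)$. All weights are $O(1/(\gamma^2n))$, so the term $5\eps^{-2}\kappa\log n$ in Lemma~\ref{lem:dom} is at most $\gamma^2p$.

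\medskip\noindent\textbf{(I) The ordinary forests.}
We seek bijections $\phi_a$ that embed the ordinary forests, trimmed if $a\in\cL$, edge-disjointly in $G_1$. For $a\in\cL$, let $P_a$ and $U_a$ be the images of the parents and of the designated leaves. We require the following.
\begin{enumerate}[(a)]
\item For every $v$, $\sum_{a\text{ ordinary}}d_{S_a}(\phi_a^{-1}(v))=d-\bar d+O(\gamma^2d)$.
\item Take any $r\le4$ distinct vertices, and specify for each whether it should lie in $P_a$ or in $U_a$. Then $\theta^rt_1+O(\gamma^2d)$ indices $a\in\cL$ meet the specification.
\end{enumerate}
Choose uniformly random admissible embeddings one after another, each with a single class. By Lemma~\ref{lem:switch}$(i)$, given the earlier embeddings, the preimages under $\phi_a$ of any $r\le4$ vertices are within total variation distance $\gamma^2$ of a uniform $r$-tuple of distinct vertices. So (a) and (b) hold w.h.p., by Azuma's inequality and the union bound.

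Expose each embedding as in Lemma~\ref{lem:sharp}, with $\eps=\gamma^2$. The forests being embedded have $(d-\bar d-2\theta t_1)n/2$ edges in total. By Azuma's inequality, w.h.p.\ the total load of every pair is at most $(d-\bar d-2\theta t_1)/n+O(\gamma^2p)$. This implicit constant does not depend on $C$. Containing embeddings that satisfy (a) and (b) is an increasing property, so Lemma~\ref{lem:dom} shows that w.h.p.\ $G_1$ has it. Fix such embeddings.

\medskip\noindent\textbf{(II) The special forests.}
We seek edge-disjoint embeddings of the trimmed absorbers and of the correctors in $G_2\setminus R$. Each absorber must have its parents on the set $P$ of its frame and its designated leaves on $U$. Moreover, we require that
\begin{equation}\label{eq:exact}
\sum_{a=1}^td_{S_a}(\phi_a^{-1}(v))=d_v\qquad\text{for every }v.
\end{equation}

First embed the absorbers at random, with three classes: the parents, the designated leaves, and the rest. By Lemmas~\ref{lem:switch} and~\ref{lem:edge}, each image is conditionally $O(1/n)$-spread. Let $\tau(v)$ be the amount still missing in~\eqref{eq:exact}, and let $\bar\tau$ be its average. By (a),
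\[
|\tau(v)-\bar\tau|\le\Delta t_0+O(\gamma^2d)\le M.
\]
Let $m_g$ be the number of edges in the $g$th group, so that $\bar\tau=\sum_g2m_g/n$. The matrix with entries $2m_g/n+(\tau(v)-\bar\tau)/M$ has row sums $2m_g$ and column sums $\tau(v)$. Rounding it by Lemma~\ref{lem:flows}$(iii)$ gives integer functions $\tau_g$ with $\sum_g\tau_g=\tau$, each satisfying the hypothesis of Lemma~\ref{lem:degrees}. Embed the groups one after another using that lemma. Then~\eqref{eq:exact} holds.

Treat each absorber and each group as one step of an exposure, with $\eps=1/10$. The load is $O((t_0+M)/n)=O(\gamma p)$, with a constant independent of $C$. So by Lemma~\ref{lem:dom}, w.h.p.\ $G_2\setminus R$ contains the required embeddings. Fix them, and let $J$ be the graph of unused edges of $G_2\setminus R$.

By (a) and~\eqref{eq:exact}, the special forests have total degree $\bar d+O(\gamma^2d)$ at $v$. Exactly $\sigma(v)$ of these edges were trimmed. Together with~\eqref{eq:deg}, this gives
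\begin{equation}\label{eq:J}
d_J(v)=p_2n-(\sigma(v)-D)-(\bar d-\sigma(v))+O(\gamma^2d)=j+O(\gamma^2d).
\end{equation}

\medskip\noindent\textbf{(III) Using the edges of $J$.}
For a pair $e$, let $\cL(e)$ be the set of $a\in\cL$ such that $e$ joins $P_a$ to $U_a$. By (b), we have $|\cL(e)|=2\theta^2t_1+O(\gamma^2d)$. Up to the same error, $|\cL(e)\cap\cL(e')|$ is $2\theta^3t_1$ if $e$ and $e'$ share one vertex, and $4\theta^4t_1$ if they are disjoint.

Let each $e\in J$ independently choose a uniformly random index in $\cL(e)$. Let $M_a$ consist of the edges that choose $a$ and meet no other edge that does so. This is a matching between $P_a$ and $U_a$. We claim that w.h.p.\ $|M_a|=O(\gamma n)$ for all $a$, and that for every pair $uv$,
\begin{align}
\sum_{a\in\cL(uv)}|M_a|&\le\theta^2jn+O(\gamma^2dn),\label{eq:size}\\
\big|\{a\in\cL(uv)\mid M_a\text{ covers $u$ or $v$}\}\big|&\ge2\theta j-O(\gamma^2d).\label{eq:cover}
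\end{align}
An edge chooses a given index with probability $O(1/d)$. An edge disjoint from $uv$ chooses an index in $\cL(uv)$ with probability $2\theta^2+O(\gamma^2)$. Since $|J|=jn/2+O(\gamma^2dn)$, Chernoff's inequality gives the bound on $|M_a|$ and~\eqref{eq:size}.

For~\eqref{eq:cover}, let $E$ be the set of edges of $J$ that share exactly one vertex with $uv$. Each chooses an index in $\cL(uv)$ with probability $\theta+O(\gamma^2)$. By~\eqref{eq:J}, with probability $1-O(n^{-3})$ the number that do so is $2\theta j+O(\gamma^2d)$. Reveal the choices outside $E$ first, and then those in $E$ one at a time. Call an edge of $E$ \emph{unlucky} if it repeats the choice of an earlier edge that meets it or lies in $E$. This has conditional probability $O(\gamma)$, so with probability $1-O(n^{-3})$ there are $O(\gamma^2d)$ unlucky edges. The other edges of $E$ choose distinct indices. Each of them belongs to the corresponding $M_a$, unless an unlucky edge makes the same choice. This proves~\eqref{eq:cover}.

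Fix such matchings. Let $P'_a$ and $U'_a$ be the parts of $P_a$ and $U_a$ not covered by $M_a$. Both have size $z-|M_a|\ge\xi n/2$. Let $\cL'(e)$ be the set of $a$ such that $e$ joins $P'_a$ to $U'_a$. Since $1/(z-|M_a|)=1/z+|M_a|/z^2+O(\gamma^2/n)$, the estimates~\eqref{eq:size} and~\eqref{eq:cover} give
\begin{equation}\label{eq:load}
\sum_{a\in\cL'(e)}\frac1{|P'_a|}\le\frac{2\theta^2t_1-2\theta j}z+\frac{\theta^2jn}{z^2}+O(\gamma^2p)=\frac{2\theta t_1-j}n+O(\gamma^2p).
\end{equation}

\medskip\noindent\textbf{(IV) Completing the ordinary forests.}
For each $a\in\cL$ in turn, choose a uniformly random admissible perfect matching between $P'_a$ and $U'_a$. Expose it as in Lemma~\ref{lem:sharp}, with $\eps=\gamma^2$. By~\eqref{eq:load} and Azuma's inequality, w.h.p.\ the total load of every pair is at most $(2\theta t_1-j)/n+O(\gamma^2p)$. By~\eqref{eq:p3}, and since $\gamma$ is small, this is at most $p_3-\gamma p/2$. Lemma~\ref{lem:dom} now shows that w.h.p.\ $G_3$ contains edge-disjoint perfect matchings between $P'_a$ and $U'_a$ for all $a\in\cL$. Together with the $M_a$, they complete all the ordinary forests.

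\medskip\noindent\textbf{(V) Completing the absorbers.}
Let $G\supseteq G'$ be any graph with degree sequence $\mathbf d$, and let $H$ consist of its unused edges. No edge of $R$ has been used, so $H\supseteq R$. The only edges still to be embedded are the trimmed edges of the absorbers. Hence~\eqref{eq:exact} gives $d_H(v)=\sigma(v)$ for every $v$. By Lemma~\ref{lem:absorb}, $H$ can be partitioned so as to fill all the frames. By K\"onig's theorem, the graph filling a frame $(P,U,\mu)$ splits into $\mu$ perfect matchings between $P$ and $U$. Giving one to each absorber of that frame completes the decomposition of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An $\alpha$-flexible forest is also $(\alpha/2)$-flexible. Take $\eta$ from Theorem~\ref{thm:fixed} for $\alpha/2$ and $\Delta$. Take $\delta\le\eta$ from Lemma~\ref{lem:couple} for $\eps=\eta$, and let $K$ be large.

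Suppose first that $t\le n/K$. By Chernoff's inequality, w.h.p.\ all degrees of $G\sim\cG(n,m)$ are $(1\pm\delta)2m/n$. Conditioned on its degree sequence $\mathbf d$, the graph $G$ has distribution $\cG(\mathbf d)$. So Lemma~\ref{lem:couple} and Theorem~\ref{thm:fixed} give the decomposition. This case only needs $\alpha t/2$ flexible forests.

Now suppose that $t>n/K$. By $(ii)$ and $(iii)$ we have $t\le n/\alpha^2$. Divide the forests into a bounded number of batches, of sizes between $n/(3K)$ and $n/K$, so that at least an $\alpha/2$ fraction of each batch is flexible. Let $m_i$ be the number of edges in the $i$th batch. Partition the edges of $G$ uniformly at random into sets of sizes $m_i$. The $i$th set has distribution $\cG(n,m_i)$, so w.h.p.\ it decomposes into the $i$th batch. The union bound finishes the proof.
\end{proof}

\section{Applications of Theorem~\ref{thm:main}}\label{sec:apps}

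\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The upper bound is trivial. Condition on $e(G)=m$, where w.h.p.\ $m\ge pn^2/3$. Then $t=\lfloor m/e(S)\rfloor\ge pn/4$. Deleting $m-te(S)$ uniformly random edges leaves a graph with distribution $\cG(n,te(S))$. By Theorem~\ref{thm:main}, w.h.p.\ it decomposes into $t$ copies of $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
The trees have $m=\binom n2$ edges in total, so $\cG(n,m)$ always equals $K_n$. By Theorem~\ref{thm:main}, for large $n$ it has the required decomposition with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
We have $d/2\le t\le d/\alpha^2$. Hence, for large $K$, Theorem~\ref{thm:fixed} applies to the constant sequence $\mathbf d=(d,\dots,d)$. By Lemma~\ref{lem:couple}, a random $d$-regular graph can be coupled so that w.h.p.\ it contains the graph $G'$ of that theorem.
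\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCT} P.~Allen, J.~B\"ottcher, D.~Clemens and A.~Taraz. Perfectly packing graphs with bounded degeneracy and many leaves. \emph{Israel J. Math.}, 2023.

\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.} 194, 2021.

\bibitem{DFRS} A.~Dudek, A.~Frieze, A.~Ruci\'nski and M.~\v Sileikis. Embedding the Erd\H os--R\'enyi hypergraph into the random regular hypergraph and Hamiltonicity. \emph{J. Combin. Theory Ser. B} 122, 2017.

\bibitem{FKMS} A.~Ferber, G.~Kronenberg, F.~Mousset and C.~Shikhelman. Packing a randomly edge-colored random graph with rainbow $k$-outs. arXiv preprint, 2014.

\bibitem{FS} A.~Ferber and W.~Samotij. Packing trees of unbounded degrees in random graphs. \emph{J. London Math. Soc.} 99, 2019.

\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park. Thresholds versus fractional expectation-thresholds. \emph{Ann. of Math.} 194, 2021.

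\bibitem{GIM} P.~Gao, M.~Isaev and B.~D.~McKay. Sandwiching random regular graphs between binomial random graphs. In \emph{Proc. SODA}, 2020.

\bibitem{GPS} P.~Gao, X.~P\'erez-Gim\'enez and C.~M.~Sato. Arboricity and spanning-tree packing in random graphs. \emph{Random Structures Algorithms} 52, 2018.

\bibitem{JLR} S.~Janson, T.~\L uczak and A.~Ruci\'nski. \emph{Random Graphs}. Wiley, 2000.

\bibitem{JKKO} F.~Joos, J.~Kim, D.~K\"uhn and D.~Osthus. Optimal packings of bounded degree trees. \emph{J. Eur. Math. Soc.} 21, 2019.

\bibitem{KSt} P.~Keevash and K.~Staden. Ringel's tree packing conjecture in quasirandom graphs. arXiv preprint, 2020.

\bibitem{KV} J.~H.~Kim and V.~H.~Vu. Sandwiching random graphs: universality between random graph models. \emph{Adv. Math.} 188, 2004.

\bibitem{KKO} F.~Knox, D.~K\"uhn and D.~Osthus. Edge-disjoint Hamilton cycles in random graphs. \emph{Random Structures Algorithms} 46, 2015.

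\bibitem{KS} M.~Krivelevich and W.~Samotij. Optimal packings of Hamilton cycles in sparse random graphs. \emph{SIAM J. Discrete Math.} 26, 2012.

\bibitem{KO} D.~K\"uhn and D.~Osthus. Hamilton decompositions of regular expanders: applications. \emph{J. Combin. Theory Ser. B} 104, 2014.

\bibitem{Mon} R.~Montgomery. Spanning trees in random graphs. \emph{Adv. Math.} 356, 2019.

\bibitem{MPS} R.~Montgomery, A.~Pokrovskiy and B.~Sudakov. A proof of Ringel's conjecture. \emph{Geom. Funct. Anal.} 31, 2021.

\bibitem{PP} J.~Park and H.~T.~Pham. A proof of the Kahn--Kalai conjecture. \emph{J. Amer. Math. Soc.} 37, 2024.

\bibitem{PSSS} H.~T.~Pham, A.~Sah, M.~Sawhney and M.~Simkin. A toolkit for robust thresholds. arXiv preprint, 2022.

\bibitem{SS} N.~Sauer and J.~Spencer. Edge disjoint placement of graphs. \emph{J. Combin. Theory Ser. B} 25, 1978.

\bibitem{Sch} A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.

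\end{thebibliography}

\end{document}
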